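\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{const}[equation]{Construction}
\newtheorem{rem}[equation]{Remark}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
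\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Ex}{\mathrm{Ex}_k}
\newcommand{\Add}{\mathrm{Add}_k}
\newcommand{\catperf}{\mathrm{Cat}^{\mathrm{perf}}_k}
\newcommand{\Mot}{\mathrm{Mot}_k}
\newcommand{\derb}{\cD^{\mathrm{b}}}
\newcommand{\Chb}{\mathrm{Ch}^{\mathrm{b}}}
\newcommand{\Acb}{\mathrm{Ac}^{\mathrm{b}}}
\newcommand{\Grb}{\mathrm{Gr}^{\mathrm{b}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cof}{\mathrm{c}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\into}{\rightarrowtail}
\newcommand{\onto}{\twoheadrightarrow}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
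\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\BAR}{Bar}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}

\title{Localising invariants of rings and ordinary exact categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a principal ideal domain, for instance $\bbZ$. We prove that the finitary localising invariants of $k$-linear dg categories are the same as the finitary functors on ordinary $k$-linear exact categories which are insensitive to idempotent completion and satisfy additivity, resolution and the suspension axiom. Hence the category of localising motives is also the universal target for invariants of Quillen's exact categories.

For rings, the resolution axiom is not needed. Over a field, every $\aleph_1$-finitary invariant of additive categories satisfying the other three axioms extends to a localising invariant of all dg categories. In particular, it is automatically derived Morita invariant and satisfies Nisnevich excision.
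\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A localising invariant is a functor on dg categories or stable $\infty$-categories which turns Karoubi sequences into fibre sequences \cite{Kel99,Tab08,BGT13}. Nielsen and Winges carry this notion over to exact $\infty$-categories in \cite{NW25}. They prove a Gillet--Waldhausen theorem, which compares the values of a finitary localising invariant on an exact $\infty$-category $\cE$ and on its stable envelope $\derb(\cE)$.

Such a comparison concerns functors which are already defined on stable $\infty$-categories. The original inputs of algebraic K-theory, however, are rings and ordinary exact categories. A functor defined only on these has no value on $\derb(\cE)$. It need not have a value on a quotient $\cE/\cU$ either, since the quotient is in general a higher category. It is therefore natural to ask how much of the theory of localising invariants is contained in the classical axioms.

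In this paper we show that, for dg categories, all of it is. Fix a principal ideal domain $k$ and a presentable stable $\infty$-category $\cX$. Let $\Ex$ be the $(2,1)$-category of small $k$-linear exact categories in the sense of Quillen, and let $\Add\subseteq\Ex$ consist of the additive categories with their split exact structures. For $k=\bbZ$, the category $\Ex$ contains all small exact categories.

\begin{defn}\label{def:axioms}
Consider the following conditions on a functor $F\colon\Ex\to\cX$.
\begin{itemize}
\item[(A)] \emph{Additivity.} $F$ preserves finite products, and the two outer terms of a conflation induce an equivalence $F(S_2\cE)\to F(\cE)\oplus F(\cE)$.
\item[(I)] \emph{Idempotent completion.} The map $F(\cE)\to F(\cE^\natural)$ is an equivalence.
\item[(S)] \emph{Suspension.} If $\cE$ is idempotent complete and $\cF\cE$ is its countable envelope, then $F(\cE)\to F(\cF\cE)\to F(\cF\cE/\cE)$ is a fibre sequence.
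\item[(R)] \emph{Resolution.} Let $\cU\subseteq\cE$ be extension-closed. Suppose that every object of $\cE$ receives a deflation from $\cU$, and that every deflation with source in $\cU$ has its kernel in $\cU$. Then $F(\cU)\to F(\cE)$ is an equivalence.
\end{itemize}
The first three conditions also make sense for functors on $\Add$.
\end{defn}

For K-theory, (A) and (R) go back to Theorems~2 and~3 of \cite{Qui73}, and (S) is the delooping of Karoubi and Schlichting \cite{Kar70,Sch04}. Write $\catperf$ for the $\infty$-category of small $k$-linear dg categories up to Morita equivalence.

\begin{theorem}[Theorem~\ref{thm:exact}]\label{intro:exact}
The functor $L\mapsto L\circ\derb$ is an equivalence from the $\infty$-category of finitary localising invariants $\catperf\to\cX$ to the $\infty$-category of finitary functors $\Ex\to\cX$ satisfying (A), (I), (S) and (R).
\end{theorem}

Consequently, the category of localising motives can be defined without reference to complexes or to homotopical input categories.

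\begin{cor}[Corollary~\ref{cor:universal}]
Let $U\colon\catperf\to\Mot$ be the universal finitary localising invariant. Then $U\circ\derb\colon\Ex\to\Mot$ is the universal finitary functor satisfying (A), (I), (S) and (R).
\end{cor}

We then turn to functors which are defined only on additive categories. For the projective modules over a ring, (A) is invariance under passage to upper triangular matrices, and (S) says that the Calkin construction deloops. Neither condition involves a non-split exact sequence or the inversion of an element. Nevertheless, we prove:

\begin{theorem}[Theorem~\ref{thm:additive}]\label{intro:additive}
Let $k$ be a field, and let $F\colon\Add\to\cX$ be an $\aleph_1$-finitary functor satisfying (A), (I) and (S). Then there are a localising invariant $\widetilde F\colon\catperf\to\cX$ and a natural equivalence
\[ \widetilde F(\Perf(\cB))\simeq F(\cB),\qquad \cB\in\Add. \]
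Over a principal ideal domain, the same holds for all $\cB$ with free morphism modules.
\end{theorem}

\begin{cor}[Corollary~\ref{cor:rings}]
Over a field, every such functor is invariant under derived Morita equivalences of algebras. It satisfies Nisnevich excision and excision for Tor-unital ideals.
\end{cor}

Both theorems rest on an approximation theorem, which we prove in Section~\ref{sec:approximation}. For K-theory, derived invariance and localisation are deduced from Waldhausen's approximation and fibration theorems \cite{Wal85,TT90,Sch06}. The proofs of these use the construction of the K-theory space and do not apply to an abstract functor. We show instead that, for \emph{any} functor satisfying (A) and (I), the failure of approximation for countable dg categories is annihilated by a single suspension.

\begin{rem}
Several ingredients are taken from earlier work. Keller \cite{Kel99} evaluates cyclic homology on pairs of dg categories and proves invariance and localisation for that particular functor. Schlichting \cite{Sch06} uses Frobenius pairs and their countable envelopes to define negative K-theory. Iterated Calkin constructions are used in \cite{CT11,BGT13}, and Calkin categories are central to the study of general invariants of stable $\infty$-categories in \cite{Efi25,RSW25}. Extending an invariant of additive categories by the $S_\bullet$-construction is an idea of McCarthy and Dundas--McCarthy \cite{McC94,DM96}. For invariants defined on exact or additive $\infty$-categories, see \cite{SW25,NW25,HM26,LLS26}. To our knowledge, none of these works extends an abstract invariant from ordinary categories to dg categories.

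We do not claim that the extension in Theorem~\ref{intro:additive} is unique or finitary, and we do not treat ring spectra as base rings.
\end{rem}

\subsection*{Conventions}
\begin{enumerate}
\item Exact and additive categories are ordinary categories. They, dg categories and the functors between them are $k$-linear. Complexes are graded homologically. Naturality on $\Ex$ may be checked strictly, since $\Ex$ is the localisation of its underlying $1$-category at the equivalences.
\item A functor is \emph{finitary} if it preserves filtered colimits, and \emph{$\aleph_1$-finitary} if it preserves $\aleph_1$-filtered colimits.
\item We identify functors on $\catperf$ with Morita invariant functors on dg categories. A \emph{Karoubi sequence} is a full inclusion followed by the quotient by it, up to Morita equivalence. A functor is \emph{localising} if it sends $0$ to $0$ and Karoubi sequences to fibre sequences.
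\item A \emph{conflation of functors} is a sequence $f'\to f\to f''$ of exact functors which is objectwise a conflation. We write $C(x)$ for the mapping cone of $\id_x$.
\end{enumerate}

\section{Additive invariants and suspensions}\label{sec:additive}

We begin by recalling the countable envelope from \cite[Appendix~B]{Kel90} and \cite[Sections~1 and~3]{Sch04}. Let $\cE$ be idempotent complete. The objects of $\cF\cE$ are the sequences of inflations $X=(X_0\into X_1\into\cdots)$ in $\cE$, regarded as ind-objects. Its conflations are the sequences isomorphic to levelwise conflations. The category $\cF\cE$ has exact countable sums, and $\cE$ is a left s-filtering subcategory. The quotient $\cF\cE/\cE$ has the same objects as $\cF\cE$, and its calculus of fractions reads
\begin{equation}\label{eq:calkin}
\Hom_{\cF\cE/\cE}(X,X')\cong\colim_n\Hom_{\cF\cE}(X,X'/X'_n).
\end{equation}
It is an exact category whose conflations are the sequences isomorphic to images of conflations.

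For arbitrary $\cE$, we put $\cF\cE:=\cF(\cE^\natural)$ and $\cQ\cE:=(\cF\cE/\cE^\natural)^\natural$. The functors $\cF$ and $\cQ$ preserve split exact categories and carry conflations of functors to conflations of functors. They commute with $\aleph_1$-filtered colimits, because objects, morphisms and conflations are specified by countably many data.

An exact category is \emph{flasque} if it has an exact endofunctor $s$ with $s\cong\id\oplus s$. This is the case if it has exact countable sums or exact countable products.

\begin{lem}\label{lem:additive}
Let $G\colon\Ex\to\cX$ be a functor.
\begin{enumerate}
\item $G$ satisfies (A) if and only if $G(0)\simeq0$ and $G(f)\simeq G(f')+G(f'')$ for every conflation of functors $f'\into f\onto f''$. The same is true for functors on $\Add$.
\item If $G$ satisfies (A), it vanishes on flasque categories.
\item\label{it:cone} Let $\cM$ be an exact category of complexes, of dg modules, or of diagrams of such. Assume that $\cM$ is closed under shifts and cones and that the standard cone sequences are conflations. Let $\cK\subseteq\cM$ be a flasque extension-closed subcategory containing all objects $C(x)$. If $G$ satisfies (A), and $\alpha\colon u\to v$ is a transformation of exact functors $\cE\to\cM$ whose cones lie in $\cK$, then $G(u)\simeq G(v)$.
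\end{enumerate}
\end{lem}
\begin{proof}
The first assertion is proved as in \cite[Proposition~1.3.2]{Wal85}. A conflation of functors is an exact functor to some $S_2\cE$, and the identities of $S_2\cE$ and of $\cE\times\cE'$ are extensions of two projections. The second assertion follows from $G(s)\simeq\id+G(s)$.

For the third, the conflations $v\into\Cone(\alpha)\onto\Sigma u$ and $u\into C(u)\onto\Sigma u$ have middle terms which factor through $\cK$. Hence $G(v)\simeq-G(\Sigma u)\simeq G(u)$.
\end{proof}

The functors we construct will not be finitary, so we need additivity for filtrations of unbounded length. The following swindle is known in the stable setting; compare \cite{Efi24,RSW25}.

\begin{lem}\label{lem:filtration}
Let $f$ be an exact functor, and let $(f_n)_{n\in\bbZ}$ be a filtration of $f$ by exact functors whose transition maps are objectwise inflations. Suppose that for every object $x$, we have $f_nx=0$ for $n\ll0$ and $f_nx=fx$ for $n\gg0$. Put $\gr_n:=f_n/f_{n-1}$. If $G$ satisfies (A), then $G(f)\simeq G(\bigoplus_n\gr_n)$.
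\end{lem}
\begin{proof}
All subquotients of the filtration are exact functors by the $3\times3$ lemma. There are conflations of functors
\[
\bigoplus_{n>0}\gr_n\into\bigoplus_{n\geq0}f/f_n\onto\bigoplus_{n>0}f/f_n,
\qquad
\bigoplus_{n<0}f_n\into\bigoplus_{n\leq0}f_n\onto\bigoplus_{n\leq0}\gr_n,
\]
in which all sums are finite on every object. After cancellation, they give $G(f/f_0)\simeq G(\bigoplus_{n>0}\gr_n)$ and $G(f_0)\simeq G(\bigoplus_{n\leq0}\gr_n)$. Adding these proves the lemma.
\end{proof}

Let $\Chb(\cE)$ be the category of bounded complexes with the termwise exact structure. Let $\Acb(\cE)$ be the subcategory of acyclic complexes, that is, of those spliced from conflations. If $\cE$ is idempotent complete, these are exactly the complexes which vanish in $\derb(\cE)$ \cite{Nee90}.

\begin{prop}\label{prop:gw}
If $G$ satisfies (A), the inclusion in degree zero induces an equivalence
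\[ G(\cE)\xrightarrow{\ \sim\ }\cofib\bigl(G(\Acb(\cE))\to G(\Chb(\cE))\bigr). \]
\end{prop}
\begin{proof}
Put $\Grb(\cE):=\bigoplus_\bbZ\cE$. Apply Lemma~\ref{lem:filtration} to the filtration of the identity of $\Chb(\cE)$ by brutal truncations. It shows that $G$ inverts the functor $\Chb(\cE)\to\Grb(\cE)$ which forgets the differential. Similarly, the canonical truncations filter the identity of $\Acb(\cE)$, with subquotients of the form $z\xrightarrow{\id}z$. So $G$ inverts the functor $\Grb(\cE)\to\Acb(\cE)$ which sends a graded object to the cone of its identity. Under these equivalences, the inclusion of $\Acb(\cE)$ becomes the endofunctor $\id\oplus\Sigma$ of $\Grb(\cE)$.

It remains to show that $G$ inverts the functor $\Grb(\cE)\times\cE\to\Grb(\cE)$ given by $\id\oplus\Sigma$ and the inclusion in degree zero. A column-finite matrix over $\bbN$ defines a functor $\bigoplus_I\cE\to\bigoplus_J\cE$, compatibly with sums and products of matrices. By (A), a column-finite matrix over $\bbZ$ therefore induces a homotopy class of maps after applying $G$, compatibly with composition. The matrix in question is invertible, because $e_0$ and the elements $e_n+e_{n+1}$ form a basis of $\bigoplus_\bbZ\bbZ$.
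\end{proof}

\begin{const}\label{const:tower}
Suppose that $G\colon\Ex\to\cX$ satisfies (A) and (I). Define
\[ (TG)(\cE):=\fib\bigl(G(\cF\cE)\to G(\cQ\cE)\bigr)\simeq\Omega G(\cQ\cE). \]
Since $\cE\to\cQ\cE$ is zero, there is a natural map $\eta_G\colon G\to TG$. The functor $TG$ satisfies (I), and it satisfies (A) by Lemma~\ref{lem:additive}. We may therefore iterate and set
\[ G_\infty:=\colim\bigl(G\xrightarrow{\eta_G}TG\xrightarrow{\eta_{TG}}T^2G\xrightarrow{\eta_{T^2G}}\cdots\bigr). \]
The functor $G_\infty$ again satisfies (A) and (I), and it is $\aleph_1$-finitary if $G$ is.
\end{const}

The choice of transition maps matters. With $\eta_{T^nG}$, as opposed to $T^n\eta_G$, each new suspension is applied directly to $\cE$. This is why countable envelopes suffice in the next section.

\begin{lem}\label{lem:tower}
If $G$ satisfies (S), then $G\to G_\infty$ is an equivalence. If the restriction of $G$ to $\Add$ satisfies (S), then $G\to G_\infty$ is an equivalence on $\Add$.
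\end{lem}
\begin{proof}
In view of (I), the hypothesis says that $\eta_G$ is an equivalence on the category in question. This category is preserved by $\cF$ and $\cQ$, so $TG$ satisfies the same hypothesis. Conclude by induction.
\end{proof}

\section{The approximation theorem}\label{sec:approximation}

\begin{defn}
A $k$-module is \emph{locally free} if all its countably generated submodules are free. An additive or dg category is \emph{locally free} if its morphism modules are locally free in each degree. A dg category is \emph{countable} if it has countably many objects and countably generated morphism modules.
\end{defn}

Over a field, every category is locally free. In general, locally free modules are flat and are closed under submodules, sums and tensor products. Products of free modules are locally free. Indeed, a submodule of $k^I$ of finite rank embeds in some $k^n$, so Pontryagin's criterion applies \cite[\S19]{Fuc70}.

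The small object argument provides a functorial quasi-equivalence $\cA^\cof\to\cA$ from a semi-free, hence locally free, dg category. The functor $(-)^\cof$ commutes with filtered colimits. If $\cA$ is locally free and $\cW$ is a full subcategory, the Drinfeld quotient $\cA/\cW$ is locally free and represents the quotient in $\catperf$ \cite{Dri04}.

\begin{const}
For a dg category $\cA$, let $Z(\cA)$ be the category of direct summands of finitely generated semi-free dg modules, with closed morphisms of degree zero. Its conflations are the short exact sequences, which split as sequences of graded modules. It is an idempotent complete Frobenius category. The projective-injective objects form the subcategory $P(\cA)$ of contractible modules.

For a full subcategory $\cW\subseteq\cA$, let $W(\cA,\cW)\subseteq Z(\cA)$ consist of the modules which lie in the thick subcategory of $\Perf(\cA)$ generated by $\cW$. Thus $W(\cA,\emptyset)=P(\cA)$. These constructions commute with filtered colimits. For $G\colon\Ex\to\cX$, put
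\[ G\ang{\cA,\cW}:=\cofib\bigl(G(W(\cA,\cW))\to G(Z(\cA))\bigr),\qquad G\ang{\cA}:=G\ang{\cA,\emptyset}. \]
\end{const}

\begin{defn}
A dg functor $f\colon\cA\to\cA'$ is a \emph{quotient by $\cW$} if $\cW\to\cA\to\cA'$ is a Karoubi sequence in $\catperf$.
\end{defn}

A quotient by $\emptyset$ is a Morita equivalence. In general, $f_!\colon\cD(\cA)\to\cD(\cA')$ has a fully faithful right adjoint $f^*$, and its kernel is the localising subcategory generated by $\cW$ \cite{Nee92}.

Until the end of the proof of Proposition~\ref{prop:null}, fix a quotient $f\colon\cA\to\cA'$ by $\cW$ between \emph{countable, locally free} dg categories. Abbreviate $Z:=Z(\cA)$, $W:=W(\cA,\cW)$, $Z':=Z(\cA')$ and $W':=P(\cA')$, and consider the square of exact categories
\[
\square:=\quad
\begin{tikzcd}
W\ar[r]\ar[d] & Z\ar[d,"f_!"]\\
W'\ar[r] & Z'.
\end{tikzcd}
\]
For any square in $\Ex$, denote by $\delta G(-)$ the total cofibre of its image under $G$. Then $\delta G(\square)$ is the cofibre of $G\ang{\cA,\cW}\to G\ang{\cA'}$.

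Objects of $Z$ are finitely presented, so taking colimits identifies $\cF Z$ with a full subcategory of the category of dg modules. Its objects are cofibrant and have countably generated free values. It contains all countably generated semi-free modules. A short exact sequence $X'\to X\to X''$ of its objects is graded split, so it is the pushout of the standard sequence
\begin{equation}\label{eq:standard}
\Sigma^{-1}X''\into C(\Sigma^{-1}X'')\onto X''
\end{equation}
along a morphism $\Sigma^{-1}X''\to X'$. Hence the conflations of $\cF Z$ are exactly the short exact sequences.

\begin{lem}\label{lem:V}
The functor $\cQ W\to\cQ Z$ is an equivalence of exact categories onto an extension-closed subcategory $V\subseteq\cQ Z$. Likewise, $\cQ W'$ is identified with a subcategory $V'\subseteq\cQ Z'$.
\end{lem}
\begin{proof}
The functor $\cF W/W\to\cF Z/Z$ is fully faithful by \eqref{eq:calkin}. The sequence \eqref{eq:standard} is a conflation of endofunctors of $Z$ which preserve $W$. It therefore defines compatible conflations of endofunctors of $\cF Z/Z$ and $\cF W/W$.

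Every conflation $X'\into X\onto X''$ of $\cF Z/Z$ is isomorphic to the image of a conflation of $\cF Z$. So it is a pushout of \eqref{eq:standard} along a morphism $\Sigma^{-1}X''\to X'$ of $\cF Z/Z$. If $X'$ and $X''$ lie in $\cF W/W$, this pushout can be formed in $\cF W/W$. This proves the assertion before idempotent completion, and it persists afterwards by \cite[Lemma~2.26]{NW25}.
\end{proof}

We now interpolate between $\square$ and $\cF\square$ by means of the extension-closed subcategories
\[ Y:=\{X\in\cF Z\mid f_!X\text{ is perfect}\},\qquad Y':=\{X'\in\cF Z'\mid X'\text{ is perfect}\}. \]
Note that $Y$ contains $Z$ and $\cF W$, and that $Y'$ contains $Z'$ and $\cF W'$.

\begin{lem}\label{lem:YV}
The projection $\cF Z\to\cQ Z$ sends $Y$ to $V$, and $\cF Z'\to\cQ Z'$ sends $Y'$ to $V'$.
\end{lem}
\begin{proof}
The second assertion is the first one for the identity of $\cA'$.

Let $X\in Y$. By \cite[Theorem~2.1]{Nee92}, there are a perfect $\cA$-module $z$ and an isomorphism $f_!z\cong f_!(X\oplus\Sigma X)$ in $\cD(\cA')$. The obstruction to lifting it to $\cD(\cA)$ is a morphism from $z$ to an object of $\ker f_!$. This morphism factors through a perfect object $w$ of $\ker f_!$. After replacing $z$ by the fibre of $z\to w$, we obtain a morphism $z\to X\oplus\Sigma X$ with cone in $\ker f_!$.

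Add to this morphism its shift. The module $z\oplus\Sigma z$ is equivalent to the cone of an endomorphism of a finitely generated semi-free module, hence to some $z_1\in Z$. We thus find $X_1\in\cF Z$ and a chain map $z_1\to X\oplus X_1$ whose cone $N\in\cF Z$ lies in $\ker f_!$. The conflation $X\oplus X_1\into N\onto\Sigma z_1$ shows that $X$ is a retract of $N$ in $\cQ Z$.

Choose a countably generated semi-free resolution of the restriction of $N$ to $\cW$, and let $N'\in\cF W$ be the induced $\cA$-module. Since $N$ lies in the localising subcategory generated by $\cW$, the map $N'\to N$ is a quasi-isomorphism, and therefore a homotopy equivalence. Null-homotopic endomorphisms of $N$ factor through $C(N)$, so $N$ is a retract of $N'\oplus C(N)$. This module lies in $\cF W$, because $W$ contains all contractible objects of $Z$.
\end{proof}

For a dg module $M$ with free values, let $\BAR(M)\to M$ be the bar resolution. Its $n$-th layer is
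\[ \bigoplus_{a_0,\dots,a_n}M(a_n)\otimes_k\cA(a_{n-1},a_n)\otimes_k\dots\otimes_k\cA(a_0,a_1)\otimes_k\cA(-,a_0). \]
Complexes of free $k$-modules are semi-free, since $k$ is a principal ideal domain. Hence $\BAR(M)$ is semi-free. The functor $\BAR$ is exact. If the values of $M$ are countably generated, then $\BAR(M)$ is countably generated and lies in $\cF Z$.

\begin{lem}\label{lem:YY}
If $G$ satisfies (A), then $G(f_!)\colon G(Y)\to G(Y')$ is an equivalence.
\end{lem}
\begin{proof}
Let $\cK\subseteq Y$ consist of the modules $X$ with $f_!X$ acyclic, and let $\cK'\subseteq Y'$ consist of the acyclic modules. Both subcategories are closed under countable sums, hence flasque.

Put $g:=\BAR\circ f^*\colon\cF Z'\to\cF Z$. The natural map $f_!g(X')\to X'$ represents the derived counit, so it is a quasi-isomorphism. In particular, $g$ restricts to an exact functor $Y'\to Y$. For $X\in Y$, both natural maps in
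\[ X\longleftarrow\BAR(X)\longrightarrow\BAR(f^*f_!X)=gf_!X \]
have their cones in $\cK$. By Lemma~\ref{lem:additive}~\eqref{it:cone}, $G(g)$ is inverse to $G(f_!)$.
\end{proof}

The key observation is that these lemmas combine as follows.

\begin{prop}\label{prop:null}
If $G$ satisfies (A) and (I), then the map $\delta G(\square)\to\delta(TG)(\square)$ induced by $\eta_G$ is null-homotopic.
\end{prop}
\begin{proof}
Consider the squares
\[
\square_1:=\quad
\begin{tikzcd}
\cF W\ar[r]\ar[d] & Y\ar[d]\\
\cF W'\ar[r] & Y'
\end{tikzcd}
\qquad\text{and}\qquad
\square_2:=\quad
\begin{tikzcd}
\cQ W\ar[r]\ar[d] & V\ar[d]\\
\cQ W'\ar[r] & V'.
\end{tikzcd}
\]
We have $\delta G(\square_1)\simeq0$ by Lemma~\ref{lem:YY}, since $\cF W$ and $\cF W'$ are flasque. We have $\delta G(\square_2)\simeq0$ by Lemma~\ref{lem:V}. By Lemma~\ref{lem:YV}, there is a commutative diagram of squares
\[
\begin{tikzcd}
\square\ar[r]\ar[d] & \square_1\ar[r]\ar[d] & \cF\square\ar[d]\\
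0\ar[r] & \square_2\ar[r] & \cQ\square
\end{tikzcd}
\]
whose outer rectangle defines $\eta_G$. The map in question thus factors through the fibre of $\delta G(\square_1)\to\delta G(\square_2)$, which is zero.
\end{proof}

\begin{theorem}[Approximation theorem]\label{thm:approximation}
Let $G\colon\Ex\to\cX$ be $\aleph_1$-finitary and satisfy (A) and (I). If $f\colon\cA\to\cA'$ is a quotient by $\cW$ between locally free dg categories, then
\[ G_\infty\ang{\cA,\cW}\longrightarrow G_\infty\ang{\cA'} \]
is an equivalence.
\end{theorem}
\begin{proof}
Suppose first that $\cA$ and $\cA'$ are countable. The cofibre of the map is $\colim_n\delta(T^nG)(\square)$. By Proposition~\ref{prop:null}, applied to the functors $T^nG$, all transition maps are null-homotopic. So the colimit vanishes.

In general, let $I$ be the poset of pairs $i=(\cA_i,\cA'_i)$ of countable, not necessarily full, dg subcategories with the following properties: $f$ maps $\cA_i$ to $\cA'_i$, and the objects of $\cW_i:=\cW\cap\cA_i$ become contractible in $\cA'_i$. This poset is $\aleph_1$-filtered, and the triples $(\cA_i,\cW_i,\cA'_i)$ have colimit $(\cA,\cW,\cA')$. The functor $\cA_i\to\cA'_i$ is a quotient by $\cW_i$ provided that
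\begin{enumerate}
\item the maps $H_*(\cA_i/\cW_i)(a,b)\to H_*\cA'_i(fa,fb)$ are bijective for all $a,b\in\cA_i$;
\item every object of $\cA'_i$ lies in the thick subcategory generated by the image of $\cA_i$.
\end{enumerate}
Both conditions hold in the colimit. The modules in the first condition are countably generated and commute with filtered colimits. So for every $i$ there is some $j\geq i$ at which the kernels and cokernels from stage $i$ vanish, and at which all objects of $\cA'_i$ lie in the required thick subcategory. Iterating and taking the union, we find an element above $i$ which satisfies both conditions.

Such elements therefore form a cofinal subposet of $I$. Since $G_\infty$ is $\aleph_1$-finitary, the theorem follows from the countable case.
\end{proof}

\begin{cor}\label{cor:localising}
Let $G\colon\Ex\to\cX$ be $\aleph_1$-finitary and satisfy (A) and (I). Then
\[ \widetilde G(\cA):=G_\infty\ang{\cA^\cof} \]
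is an $\aleph_1$-finitary localising invariant of dg categories. There are natural equivalences
\begin{enumerate}
\item\label{it:pairs} $\widetilde G(\cA/\cW)\simeq G_\infty\ang{\cA,\cW}$ for locally free dg categories $\cA$;
\item\label{it:split} $\widetilde G(\Perf(\cB))\simeq G_\infty(\cB)$ for locally free additive categories $\cB$.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorem~\ref{thm:approximation}, the functor $G_\infty\ang{-}$ inverts Morita equivalences between locally free dg categories. So $\widetilde G$ is Morita invariant and agrees with $G_\infty\ang{-}$ on locally free dg categories. It is $\aleph_1$-finitary by construction. Applying the theorem to $\cA\to\cA/\cW$ gives \eqref{it:pairs}.

Every Karoubi sequence is equivalent to one of the form $\cW\to\cA\to\cA/\cW$ with $\cA$ locally free. Let $\cW^+$ be the dg category of modules belonging to $W(\cA,\cW)$. It is locally free and Morita equivalent to $\cW$. As it is closed under shifts, cones and summands, we have $Z(\cW^+)\simeq W(\cA,\cW)$ and $P(\cW^+)\simeq P(\cA)$. The inclusions $P(\cA)\subseteq W(\cA,\cW)\subseteq Z(\cA)$ therefore give a fibre sequence
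\[ G_\infty\ang{\cW^+}\to G_\infty\ang{\cA}\to G_\infty\ang{\cA,\cW}. \]
By \eqref{it:pairs}, this shows that $\widetilde G$ is localising.

Finally, regard $\cB$ as a dg category concentrated in degree zero. Then $Z(\cB)\simeq\Chb(\cB^\natural)$ and $P(\cB)\simeq\Acb(\cB^\natural)$ as exact categories. So \eqref{it:split} follows from Proposition~\ref{prop:gw} and (I).
\end{proof}

\section{Invariants of additive categories}\label{sec:rings}

To apply Corollary~\ref{cor:localising} to a functor on $\Add$, we first extend the functor to $\Ex$. The following argument goes back to \cite[1.3.3--1.3.5]{Wal85} and \cite{McC94}.

\begin{prop}\label{prop:additivisation}
Let $F\colon\Add\to\cX$ be $\aleph_1$-finitary and satisfy (A) and (I). Then $F$ extends, functorially in $F$, to an $\aleph_1$-finitary functor $G\colon\Ex\to\cX$ satisfying (A) and (I).
\end{prop}
\begin{proof}
For a functor $\Phi\colon\Ex\to\cX$ preserving finite products, put
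\[ (D\Phi)(\cE):=\Omega\lvert\Phi(S_\bullet\cE)\rvert. \]
This functor also preserves finite products. The inclusion of the $1$-skeleton defines a map $\iota_\Phi\colon\Phi\to D\Phi$. The $2$-simplices provide a homotopy $\iota_\Phi\Phi(d_1)\simeq\iota_\Phi(\Phi(d_0)+\Phi(d_2))$. Hence
\[ \iota_\Phi\circ\Phi(f)\simeq\iota_\Phi\circ\Phi(f'\oplus f'') \]
for every conflation of functors $f'\into f\onto f''$.

There is a natural decomposition $\Phi(S_2\cE)\simeq\Phi(\cE)^{\oplus2}\oplus\overline\Phi(\cE)$. The projection onto the first summand is induced by the endofunctor which replaces a conflation by the split conflation with the same outer terms. Apply the displayed homotopy to the identity of $S_2\cE$, written as an extension of its two projections. It follows that $\overline\Phi(\cE)\to\overline{D\Phi}(\cE)$ is null-homotopic. Consequently, the colimit $D^\infty\Phi$ of the maps $\iota_{D^n\Phi}$ satisfies (A).

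Now let $\Phi(\cE)$ be the value of $F$ on the additive category underlying $\cE$, and put $G(\cE):=(D^\infty\Phi)(\cE^\natural)$. This functor is $\aleph_1$-finitary and satisfies (I). It satisfies (A) by Lemma~\ref{lem:additive}.

If $\cB$ is split exact, so is $S_n\cB$: its objects are sums of the projective objects $(0\to\dots\to0\to b=\dots=b)$. By (A) for $F$, the Segal maps $\Phi(S_n\cB)\to\Phi(\cB)^{\oplus n}$ are equivalences. Thus $\lvert\Phi(S_\bullet\cB)\rvert\simeq\Sigma\Phi(\cB)$, and $\iota_\Phi$ is an equivalence on $\Add$. By induction, so are all the maps $\iota_{D^n\Phi}$. Therefore $G(\cB)\simeq F(\cB^\natural)\simeq F(\cB)$.
\end{proof}

\begin{theorem}\label{thm:additive}
Let $F\colon\Add\to\cX$ be $\aleph_1$-finitary and satisfy (A), (I) and (S). Then there is an $\aleph_1$-finitary localising invariant $\widetilde F\colon\catperf\to\cX$, depending functorially on $F$, such that
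\[ \widetilde F(\Perf(\cB))\simeq F(\cB) \]
naturally in locally free additive categories $\cB$.
\end{theorem}
\begin{proof}
Let $G$ be the extension from Proposition~\ref{prop:additivisation}, and put $\widetilde F:=\widetilde G$. By Corollary~\ref{cor:localising} and Lemma~\ref{lem:tower},
\[ \widetilde F(\Perf(\cB))\simeq G_\infty(\cB)\simeq G(\cB)\simeq F(\cB).\qedhere \]
\end{proof}

For an algebra $R$, write $F(R)$ for the value of $F$ on the finitely generated projective $R$-modules.

\begin{cor}\label{cor:rings}
Let $k$ be a field and let $F$ be as in Theorem~\ref{thm:additive}.
\begin{enumerate}
\item If $R$ and $R'$ are derived Morita equivalent $k$-algebras, then $F(R)\simeq F(R')$.
\item Let $R\to R'$ be an \'etale map of commutative $k$-algebras, and let $s\in R$ satisfy $R/sR\cong R'/sR'$. Then
\[ F(R)\simeq F(R[s^{-1}])\times_{F(R'[s^{-1}])}F(R'). \]
\item Let $R\to R'$ be a map of $k$-algebras which takes an ideal $I$ isomorphically to an ideal of $R'$. If $\mathrm{Tor}^R_i(R/I,R/I)=0$ for all $i>0$, then
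\[ F(R)\simeq F(R/I)\times_{F(R'/I)}F(R'). \]
\end{enumerate}
\end{cor}
\begin{proof}
These statements hold for every localising invariant. The first holds by definition, the second by \cite[Theorem~2.6.3 and Section~5]{TT90}, and the third by \cite{Tam18}. They transfer to $F$ by the naturality in Theorem~\ref{thm:additive}.
\end{proof}

\section{Invariants of exact categories}\label{sec:exact}

Call a functor $\Ex\to\cX$ a \emph{Quillen invariant} if it is finitary and satisfies (A), (I), (S) and (R).

Let $\cC(\cE)$ be the dg category of bounded complexes over $\cE^\natural$, and let $\cW_\cE\subseteq\cC(\cE)^\cof$ be the full subcategory of objects lying over acyclic complexes. We use $\cC(\cE)^\cof/\cW_\cE$ as a model for $\derb(\cE)\in\catperf$.

\begin{lem}\label{lem:restriction}
If $L\colon\catperf\to\cX$ is a finitary localising invariant, then $L\circ\derb$ is a Quillen invariant.
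\end{lem}
\begin{proof}
The functor $\derb$ preserves filtered colimits, and (I) is built into its definition. A conflation of functors induces a cofibre sequence of derived functors, which gives (A). In the situation of (R), the functor $\derb(\cU)\to\derb(\cE)$ is fully faithful by \cite[Theorem~12.1]{Kel96}, and its image generates. Condition (S) follows from \cite[Proposition~2.6]{Sch04}, or from \cite[Lemma~5.3]{NW25}.
\end{proof}

Conversely, let $F$ be a Quillen invariant. Then $F\simeq F_\infty$ by Lemma~\ref{lem:tower}. So $\widetilde F\simeq F\ang{(-)^\cof}$ is a finitary localising invariant by Corollary~\ref{cor:localising}. The evident exact functor $Z(\cC(\cE)^\cof)\to\Chb(\cE^\natural)$ sends $W(\cC(\cE)^\cof,\cW_\cE)$ to $\Acb(\cE^\natural)$. Using Proposition~\ref{prop:gw}, we obtain a map
\begin{equation}\label{eq:c}
c_\cE\colon\widetilde F(\derb(\cE))\simeq F\ang{\cC(\cE)^\cof,\cW_\cE}\longrightarrow F(\Chb(\cE^\natural))/F(\Acb(\cE^\natural))\simeq F(\cE),
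\end{equation}
which is natural in $\cE$ and in $F$. Its source only involves graded split sequences of complexes, whereas its target involves all termwise conflations. We first show that this makes no difference for certain Frobenius categories, and then reduce to that case.

For a locally free dg category $\cA$, totalisation is a dg functor from $\cC(Z(\cA))$ to the dg category of modules in $Z(\cA)$. It sends acyclic complexes to contractible modules. The resulting natural sequence
\begin{equation}\label{eq:rickard}
\derb(P(\cA))\to\derb(Z(\cA))\xrightarrow{\Tot}\Perf(\cA)
\end{equation}
is a Karoubi sequence. Indeed, the bounded derived category of a Frobenius category modulo the bounded complexes of projectives is its stable category \cite{KV87,Ric89}, and the stable category of $Z(\cA)$ is dense in $\Perf(\cA)$.

\begin{lem}\label{lem:frobenius}
Let $\cA$ be a locally free dg category such that $P(\cA)$ is flasque. Then $c_{Z(\cA)}$ is an equivalence.
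\end{lem}
\begin{proof}
Write $Z:=Z(\cA)$ and $P:=P(\cA)$. Totalisation is also an exact functor $\Chb(Z)\to Z$ for the termwise exact structure, and it sends $\Acb(Z)$ to $P$. Consider the maps
\[ \widetilde F(\derb(Z))\xrightarrow{\ c_Z\ }F(\Chb(Z))/F(\Acb(Z))\xrightarrow{\Tot}F(Z)/F(P)\simeq\widetilde F(\cA). \]
Under the equivalence of Proposition~\ref{prop:gw}, the second map is the projection $F(Z)\to F(Z)/F(P)$. It is an equivalence because $F(P)\simeq0$. The composite is induced by the second functor in \eqref{eq:rickard}, so its fibre is $\widetilde F(\derb(P))$. This vanishes because $\widetilde F\circ\derb$ satisfies (A).
\end{proof}

The next proposition is the only place where (R) is used.

\begin{prop}\label{prop:zigzag}
Let $\cE$ be an idempotent complete exact category. There are a locally free dg category $\cY$ with $P(\cY)$ flasque, and exact functors
\[ \cE\longrightarrow\cM\xleftarrow{\ \psi\ }Z(\cY) \]
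which are inverted by every Quillen invariant $F$.
\end{prop}
\begin{proof}
Let $\cH$ be the opposite of the Grothendieck category of left exact functors from $\cE$ to $k$-modules. It is a complete and cocomplete abelian category with exact products and enough projectives. By the dual of the Gabriel--Quillen embedding theorem, $\cE$ is an extension-closed, right special subcategory of $\cH$. Hence $\derb(\cE)\to\cD(\cH)$ is fully faithful \cite[Theorem~12.1]{Kel96}. Its image is thick because $\derb(\cE)$ is idempotent complete \cite{BS01}. Let $\cM$ be the category of complexes over $\cH$ which lie in this image, with all short exact sequences as conflations.

Choose a projective resolution in $\cH$ of each object of $\cE$. Let $\Lambda$ be the semi-free replacement of the dg category of these resolutions, and let $\rho$ be the resulting dg functor from $\Lambda$ to complexes over $\cH$.

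To keep all categories small, fix a strong limit cardinal $\kappa$ of uncountable cofinality larger than the cardinalities of $k$, $\cE$, $\Lambda$ and the chosen resolutions. We tacitly restrict to objects of $\cH$ and to $\Lambda$-modules of cardinality less than $\kappa$. All constructions below preserve this restriction.

\emph{Step 1: $F(\cE)\to F(\cM)$ is an equivalence.}
The acyclic complexes in $\cM$ are closed under countable products, so they form a flasque subcategory.

By \cite[Theorem~1.6]{SW25}, $\derb(\cE)$ has a bounded heart structure $(\cD_{\geq0},\cD_{\leq0})$ with heart $\cE$. That is, $\cD_{\geq0}$ is closed under extensions and cofibres, $\cD_{\leq0}$ is closed under extensions and fibres, and their intersection is $\cE$. Moreover, every object lies in $\cD_{\geq-n}\cap\cD_{\leq n}$ for some $n$, and every object $X$ fits into a fibre sequence
\begin{equation}\label{eq:heart}
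X'\to x\to X\qquad\text{with }X'\in\cD_{\geq0}\text{ and }x\in\cD_{\leq0}.
\end{equation}
Let $\cM_n\subseteq\cM$ be the preimage of $\cD_{\geq0}\cap\cD_{\leq n}$, and put $\cM_\infty:=\bigcup_n\cM_n$.

The homology of a complex in $\cM_0$ is concentrated in degree zero. So $\tau_{\geq0}$ and $H_0\colon\cM_0\to\cE$ are exact functors. The inflation $\tau_{\geq0}X\into X$ has acyclic cokernel, and the deflation $\tau_{\geq0}X\onto H_0X$ has acyclic kernel. By (A), $F(H_0)$ is inverse to $F(\cE)\to F(\cM_0)$.

Next, (R) applies to $\cM_n\subseteq\cM_{n+1}$ for $n\geq0$. The fibre of a morphism from $\cD_{\leq n}$ to $\cD_{\leq n+1}$ lies in $\cD_{\leq n}$, which gives the condition on kernels. Given $X\in\cM_{n+1}$, choose a sequence \eqref{eq:heart}. Then $x$ is an extension of two objects of $\cD_{\geq0}$, so $x\in\cE$. Represent $x\to X$ by a chain map $r\to X$ from a projective resolution of $x$. Then $r\oplus\Sigma^{-1}C(X)\to X$ is an epimorphism with source in $\cM_0$ and kernel in $\cM_n$. As $F$ is finitary, we conclude that $F(\cM_0)\simeq F(\cM_\infty)$.

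Finally, the conflations $X\into C(X)\onto\Sigma X$ show that $\Sigma$ induces $-\id$ on $F(\cM_\infty)$. Hence $F$ inverts the inclusions $\Sigma^{-m}\cM_\infty\subseteq\Sigma^{-m-1}\cM_\infty$. The union of these categories is $\cM$, which completes the first step.

\emph{Step 2: the functor $\psi$.}
Let $\cN$ be the category of all perfect dg $\Lambda$-modules, with all short exact sequences as conflations. Let $\cN^\fr\subseteq\cN$ consist of the modules with free values, and let $Y\subseteq\cN^\fr$ consist of the perfect modules which are summands of semi-free modules.

Let $\cY$ be the dg category on the objects of $Y$. Its morphism modules embed in products of free modules, so it is locally free. It is closed under shifts, cones and summands, so $Z(\cY)\simeq Y$. The acyclic objects in each of $Y$, $\cN^\fr$ and $\cN$ are closed under countable sums. In particular, $P(\cY)$ is flasque.

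The dg functor $\varphi(X):=\Hom(\rho(-),X)$ from complexes over $\cH$ to $\Lambda$-modules is exact and preserves products and quasi-isomorphisms. Its left adjoint $\psi$ extends $\rho$. The unit $M\to\varphi\psi M$ is a quasi-isomorphism for representable $M$. It is therefore one for every $M\in Y$, since $M$ is a homotopy retract of a finitely generated semi-free module. Thus $\psi$ and $\varphi$ induce inverse equivalences between $\Perf(\Lambda)$ and $\derb(\cE)$. They restrict to exact functors $\psi\colon Y\to\cM$ and $\varphi\colon\cM\to\cN$.

\emph{Step 3: $F(\psi)$ has a left inverse.}
The bar resolution is an exact functor $\cN^\fr\to Y$. By Lemma~\ref{lem:additive}~\eqref{it:cone}, it induces an inverse of $F(Y)\to F(\cN^\fr)$. Every module has a surjective semi-free resolution, and submodules of free $k$-modules are free. So (R) gives $F(\cN^\fr)\simeq F(\cN)$. Applying Lemma~\ref{lem:additive}~\eqref{it:cone} to the unit shows that $F(\varphi)F(\psi)$ is the resulting equivalence $F(Y)\to F(\cN)$.

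\emph{Step 4: $F(\psi)$ has a right inverse.}
Let $\cR$ be the category of triples $(M,X,\alpha)$ with $M\in\cN$, $X\in\cM$ and $\alpha\colon M\to\varphi X$ a quasi-isomorphism. Since $\varphi$ is exact, $\cR$ is an exact category with componentwise conflations. It is closed under shifts and cones. The triples with acyclic components are closed under countable products, so they form a flasque subcategory.

The projection $p\colon\cR\to\cM$ has the section $X\mapsto(\varphi X,X,\id)$. The natural map $(M,X,\alpha)\to(\varphi X,X,\id)$ has acyclic cone, so $F(p)$ is an equivalence.

Let $\cR^\fr\subseteq\cR$ consist of the triples with $M\in\cN^\fr$. Choosing a surjective semi-free resolution of $M$ shows, as in Step~3, that (R) applies to this inclusion. Hence $F(p)\colon F(\cR^\fr)\to F(\cM)$ is an equivalence. On $\cR^\fr$, the adjoint of $\BAR(M)\to M\to\varphi X$ is a natural quasi-isomorphism $\psi\BAR(M)\to X$. By Lemma~\ref{lem:additive}~\eqref{it:cone}, the equivalence $F(p)$ factors through $F(\psi)$.
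\end{proof}

\begin{theorem}\label{thm:exact}
The functors $L\mapsto L\circ\derb$ and $F\mapsto\widetilde F$ are inverse equivalences between the $\infty$-category of finitary localising invariants $\catperf\to\cX$ and the $\infty$-category of Quillen invariants $\Ex\to\cX$.
\end{theorem}
\begin{proof}
Let $L$ be a finitary localising invariant. The Karoubi sequence \eqref{eq:rickard} gives an equivalence
\[ (L\circ\derb)\ang{\cA^\cof}\xrightarrow{\ \sim\ }L(\cA), \]
which is natural in $\cA$ and in $L$.

Conversely, let $F$ be a Quillen invariant. We have to show that the natural map $c$ of \eqref{eq:c} is an equivalence. By Lemma~\ref{lem:restriction}, its source is also a Quillen invariant. So both its source and its target invert the functors $\cE\to\cE^\natural\to\cM\leftarrow Z(\cY)$ provided by Proposition~\ref{prop:zigzag}. The map $c_{Z(\cY)}$ is an equivalence by Lemma~\ref{lem:frobenius}. By naturality, so is $c_\cE$.
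\end{proof}

\begin{cor}\label{cor:universal}
Restriction along $U\circ\derb\colon\Ex\to\Mot$ identifies $\Fun^{\mathrm L}(\Mot,\cX)$ with the $\infty$-category of Quillen invariants $\Ex\to\cX$.
\end{cor}
\begin{proof}
Combine Theorem~\ref{thm:exact} with the universal property of $U$ \cite{Tab08,CT11,BGT13}.
\end{proof}

We close by relating Definition~\ref{def:axioms} to the localisation condition of \cite[Definition~5.1]{NW25}.

\begin{cor}
Let $k=\bbZ$. For a finitary functor $F\colon\Ex\to\cX$ with $F(0)\simeq0$, the following are equivalent:
\begin{enumerate}
\item\label{it:q} $F$ is a Quillen invariant;
\item\label{it:left} $F(\cU)\to F(\cE)\to F(\cE/\cU)$ is a fibre sequence whenever $\cU\subseteq\cE$ is left special and the exact $\infty$-category $\cE/\cU$ is an ordinary category;
\item\label{it:right} the same holds for right special subcategories;
\item\label{it:derived} $F$ sends a sequence of exact categories with zero composite to a fibre sequence whenever $\derb$ sends it to a Karoubi sequence.
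\end{enumerate}
\end{cor}
\begin{proof}
Theorem~\ref{thm:exact} shows that \eqref{it:q} implies \eqref{it:derived}, and \eqref{it:derived} implies \eqref{it:left} by \cite[Lemma~5.3]{NW25}.

Assume \eqref{it:left}. Each condition of Definition~\ref{def:axioms} concerns left special inclusions with ordinary quotient. For (I) and (R), the quotient is zero. For (S), it is Schlichting's quotient; see the proof of \cite[Proposition~5.8]{NW25}. For (A), use the split inclusions $\cE\subseteq\cE\times\cE'$ and $\cE\subseteq S_2\cE$, the latter given by $x\mapsto(x=x\to0)$. Thus \eqref{it:q} holds.

Since \eqref{it:derived} is invariant under passage to opposite categories, it is also equivalent to \eqref{it:right}.
\end{proof}

\end{document}
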